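\documentclass{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\PP}{\mathbf{P}^{1}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{N}
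\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Generalized Fermat equations for almost all prime exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r \geq 31$ be a prime and let $d$ be any positive integer which is not a
sum of two coprime $r$-th powers. We show that $x^{r}+y^{r}=dz^{p}$ has no
solution with $x,y$ coprime and $z \neq 0$ for a set of primes $p$ of Dirichlet
density one; in fact, the reciprocals of the remaining primes have a finite
sum. We obtain a positive density of exponents when $7 \leq r \leq 29$, and
also for every equation $ax^{p}+by^{p}+cz^{p}=0$ with $a \pm b \pm c \neq 0$.
\end{abstract}

\maketitle

\section{Introduction} \label{intro}

Let $r \geq 5$ be a prime and let $d$ be a positive integer. For a prime $p$,
a {\it primitive solution} of the generalized Fermat equation
\begin{equation} \label{eq:main}
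x^{r}+y^{r} = dz^{p}
\end{equation}
will mean a solution in integers with $\gcd(x,y)=1$ and $z \neq 0$. Write
$\cP_{r,d}$ for the set of primes $p$ for which there is such a solution. If
$d$ is a sum of the $r$-th powers of two coprime integers, then one may take
$z=1$, and $\cP_{r,d}$ contains every prime. For all other $d$ it is
conjectured that $\cP_{r,d}$ is finite; this would follow from the $abc$
conjecture. By combining level lowering for Hilbert modular forms with a
theorem of Bombieri, Masser, and Zannier \cite{BMZ} on curves in tori and a
theorem of Mikawa \cite{Mikawa} on primes in progressions, we show that the
conjectured dichotomy holds for almost all exponents.

\begin{mainthm} \label{mt1}
Assume that $d$ is not a sum of the $r$-th powers of two coprime integers.
If $r \geq 31$, then
\begin{equation} \label{eq:sum}
\sum_{p \in \cP_{r,d}} \frac{1}{p} < \infty;
\end{equation}
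in particular, (\ref{eq:main}) has no primitive solution for a set of primes
$p$ of Dirichlet density one. If $7 \leq r \leq 29$, then (\ref{eq:main}) has
no primitive solution for a set of primes $p$ of positive lower logarithmic
density.
\end{mainthm}

The hypothesis holds, for instance, whenever $3 \leq d \leq 2^{r}-2$. We do
not prove that $\cP_{r,d}$ is finite, and we obtain nothing when $d$ is a sum
of two coprime $r$-th powers.

The signature $(r,r,p)$ is one of those treated in Darmon's program
\cite{Darmon}. Freitas \cite{Freitas} attached Frey curves over totally real
fields to (\ref{eq:main}), and the equation has been resolved for certain small
$r$ and $d$; see for example \cite{BCDF} for $r=5,13$ and $d=3$. For general
$r$, the closest earlier result of which we are aware is that of Freitas and
Najman \cite{FN}. For infinitely many $d$, they exclude the solutions with
$2 \mid x+y$ or $r \mid x+y$ for a positive density of $p$. Theorem~\ref{mt1}
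applies to all primitive solutions, and to every $d$ for which its conclusion
could be true.

Our argument also applies to products of linear forms, where it gives the
following.

\begin{mainthm} \label{mt2}
Let $L_{1},\dots,L_{n} \in \Q[x,y]$, $n \geq 3$, be pairwise non-proportional
linear forms. Assume that there is no point of $\Q^{2}$ at which each $L_{i}$
takes one of the values $\pm 1$. Let $\cP$ be the set of primes $p$ for which
there is a point of $\Q^{2}$ at which each $L_{i}$ is a non-zero $p$-th power.
Then the complement of $\cP$ has positive lower logarithmic density. If
$n \geq 17$, then $\sum_{p \in \cP} 1/p < \infty$.
\end{mainthm}

Taking $n=3$, we see that if $a,b,c$ are non-zero integers with
$a \pm b \pm c \neq 0$ for all choices of signs, then
$$ax^{p}+by^{p}+cz^{p}=0$$
has no solution with $xyz \neq 0$ for a set of $p$ of positive lower
logarithmic density. Halberstadt and Kraus \cite{HK} obtained a positive
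density of exponents when $a,b,c$ are odd and pairwise coprime.

The starting point of the proofs goes back to Sophie Germain: modulo a prime
$q=kp+1$, every non-zero $p$-th power is a $k$-th root of unity. A solution of
(\ref{eq:main}) gives a point of $\PP$ at which $s=(r+1)/2$ rational functions,
independent of $p$, take values which are $p$-th powers. In Section~\ref{s2} we
show that it is enough to establish two facts, valid for most primes $q$ as long
as $k$ is somewhat smaller than $q^{s/(2s+2)}$:
\begin{enumerate}
\item a point modulo $q$ at which each function is $0$, $\infty$, or a $k$-th
root of unity lifts to a point in characteristic zero at which each function is
$0$, $\infty$, or a root of unity;
\item the point coming from a solution does not reduce to the cusp $x+y=0$.
\end{enumerate}

For $s=2$, statement (1) is essentially the count of the prime factors of
Wendt's determinants used by Adleman and Heath-Brown \cite{AHB} for the first
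case of Fermat's last theorem, and our positive density statements follow their
method. Density one requires $k$ to be as large as $q^{15/32}$. We reach this
range in Section~\ref{s3} by replacing the equations of degree $k$ with two
multiplicative relations of degree about $k^{1/s}$. Resultants have been applied
to points of small order and to multiplicative relations modulo primes in
\cite{CKSZ} and \cite{BCMOS}.

Statement (2) cannot be proved by working modulo $q$, since the cusp may well
satisfy all of the local conditions. We deduce it in Section~\ref{s4} from level
lowering and the finiteness of the set of newforms of bounded level. The use of
Frey curves together with primes $q \equiv 1 \pmod{p}$ is due to Kraus
\cite{Kraus}, who applied it to one exponent at a time. Theorems~\ref{mt1}
and~\ref{mt2} are then proved in Section~\ref{s5}.

\subsection*{Notation}

The letters $p,q,r,\ell$ denote primes, and $\pi(X;m)$ is the number of primes
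$q \leq X$ with $q \equiv 1 \pmod{m}$. The {\it lower logarithmic density} of a
set $\cP$ of primes is
$$\liminf_{X \to \infty} \frac{1}{\log X} \sum_{p \in \cP,\; p \leq X}
\frac{\log p}{p}.$$
We call a set of primes {\it thin} if, for some $\delta>0$, it has
$O(X/(\log X)^{1+\delta})$ elements up to $X$.

We regard $\Qbar$ as a subfield of $\C$. For each $q$ we choose a place of
$\Qbar$ above $q$, and thus a map $\PP(\Qbar) \to \PP(\bar{\F}_{q})$ which we
call reduction modulo $q$. The absolute logarithmic height is written $h$; the
height of a polynomial is that of the affine point formed by its coefficients.

\section{Auxiliary primes} \label{s2}

\subsection{Progressions with large moduli} \label{s21}

We need primes $q \equiv 1 \pmod{p}$ with $q$ smaller than $p^{2}$. For almost
all moduli these are supplied by the following lower bound, which is proved in
\cite{Mikawa}; see also \cite[Chapter 8]{Harman}.

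\begin{proposition} \label{prop:mikawa}
Let $\frac12 < \alpha < \beta < \frac{17}{32}$. There is $c>0$ such that, for
all large $X$ and all $Q$ with $X^{\alpha} \leq Q \leq X^{\beta}$, the inequality
$$\pi(X;m) \geq \frac{cX}{\varphi(m)\log X}$$
holds for all but $O(Q/(\log X)^{2})$ integers $m$ with $Q < m \leq 2Q$.
\end{proposition}

If one is content with an average over the moduli, then larger exponents are
available.

\begin{proposition} \label{prop:fouvry}
Suppose that $N \geq 1$ and $\alpha = 0.61$, or that $N=1$ and $\alpha = 0.668$.
Then for large $X$ we have
$$\sum_{p > X^{\alpha}} \pi(X;Np) \gg \frac{X}{\log X}.$$
\end{proposition}
\begin{proof}
The second case follows from Fouvry's theorem \cite{Fouvry} that $q-1$ has a
prime factor at least $q^{0.6687}$ for $\gg X/\log X$ primes $q \leq X$.

For the first case we use the method of Goldfeld \cite{Goldfeld} and Motohashi
\cite{Motohashi}. With $\Lambda$ the von Mangoldt function, we have
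$$\sum_{m} \Lambda(m)\pi(X;Nm) =
\sum_{\substack{q \leq X \\ q \equiv 1 \; (N)}} \log \frac{q-1}{N}
\sim \frac{X}{\varphi(N)}.$$
Fix a small $\epsilon>0$. We apply the Bombieri--Vinogradov theorem to the terms
with $m \leq X^{1/2-\epsilon}$, and the Brun--Titchmarsh inequality
\begin{equation} \label{eq:bt}
\pi(X;m) \leq \frac{2X}{\varphi(m)\log (X/m)} \qquad (m<X)
\end{equation}
of \cite[Theorem 2]{MV} to the other terms with $m \leq X^{\alpha}$. Together
these terms contribute at most
$$\left( \frac12 - \epsilon + \int_{1/2-\epsilon}^{\alpha} \frac{2\,du}{1-u}
+ o(1) \right) \frac{X}{\varphi(N)}.$$
Since $2\log(50/39) < 0.497$, the constant here is less than $1$ when $\epsilon$
is small. The prime powers $m > X^{\alpha}$ which are not prime contribute
$O(X^{1-\alpha/2}\log X)$, because $\pi(X;Nm) \leq X/m$. Thus
$\sum_{p>X^{\alpha}} \pi(X;Np)\log p \gg X$, and the proposition follows.
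\end{proof}

\subsection{A criterion for sparseness} \label{s22}

The next proposition converts a bound on the auxiliary primes into a bound on
the exponents. The argument for the second part is that of \cite{AHB}.

\begin{proposition} \label{prop:criterion}
Let $\cP$ be a set of primes, let $N \geq 1$, and let $\frac12 < \theta < 1$.
Suppose that for every $\alpha$ with $\theta < \alpha < 1$ there is $\delta>0$
such that
\begin{equation} \label{eq:hyp}
\sum_{p \in \cP,\; p > X^{\alpha}} \pi(X;Np) \ll \frac{X}{(\log X)^{1+\delta}}.
\end{equation}
\begin{enumerate}
\item If $\theta < \frac{17}{32}$, then $\sum_{p \in \cP} 1/p < \infty$.
\item If $\theta < 0.61$, or if $N=1$ and $\theta < 0.668$, then the complement
of $\cP$ has positive lower logarithmic density.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), choose $\theta < \alpha < \alpha' < \beta < \frac{17}{32}$; we may
assume that $\delta \leq 1$. When $X$ is large, the moduli $Np$ with
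$X^{\alpha} < p \leq X^{\alpha'}$ lie in $O(\log X)$ intervals $(Q,2Q]$ to which
Proposition~\ref{prop:mikawa} applies. The reciprocals of the exceptional moduli
in these intervals have sum $O(1/\log X)$. For the other moduli we have
$1/p \ll \pi(X;Np)(\log X)/X$. Hence (\ref{eq:hyp}) gives
$$\sum_{p \in \cP,\; X^{\alpha} < p \leq X^{\alpha'}} \frac1p
\ll (\log X)^{-\delta}.$$
Put $\kappa = \alpha'/\alpha$ and take $\log X = \kappa^{j}$ for all large
integers $j$. The resulting intervals $(X^{\alpha},X^{\alpha'}]$ contain all
large primes, and $\sum_{j} \kappa^{-j\delta}$ converges. This proves (1).

For (2), let $\alpha$ be as in Proposition~\ref{prop:fouvry}. Comparing that
proposition with (\ref{eq:hyp}), we find $c>0$ such that
\begin{equation} \label{eq:good}
\sum_{p \notin \cP,\; p > X^{\alpha}} \pi(X;p) \geq \frac{cX}{\log X}
\end{equation}
for large $X$. Let $0<\eta<\frac12$. By the upper bound sieve
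\cite[Theorem 3.12]{HR}, for $k \leq X^{\eta}$ the number of $p \leq X/k$ with
$kp+1$ prime is $O\bigl(X/(\varphi(k)(\log X)^{2})\bigr)$, with an absolute
constant. Summing over $k$, we see that for large $X$ the primes $p > X^{1-\eta}$
contribute $O(\eta X/\log X)$ to (\ref{eq:good}). Fix $\eta$ so that this is at
most half of the right-hand side. For $p \leq X^{1-\eta}$ we have
$\pi(X;p) \ll X/(p\log X)$ by (\ref{eq:bt}). The sum of $1/p$ over the primes
$p \notin \cP$ in $(X^{\alpha},X]$ is therefore bounded away from zero. As
$\log p > \alpha \log X$ for these $p$, we obtain (2).
\end{proof}

\section{Local points of small order} \label{s3}

\subsection{Special points} \label{s31}

Let $s \geq 2$ and let $g_{1},\dots,g_{s} \in \Qbar(T)^{\times}$. For
$v \in \Z^{s}$ write $g^{v} = \prod g_{i}^{v_{i}}$ and $|v| = \max |v_{i}|$. We
assume throughout this section that the $g_{i}$ are {\it independent}, meaning
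that $g^{v}$ is non-constant for every $v \neq 0$.

\begin{definition} \label{def:special}
A point $t \in \PP(\Qbar)$ is {\it special} if each $g_{i}(t)$ is $0$, $\infty$,
or a root of unity.
\end{definition}

Let $\Sigma \subseteq \PP(\Qbar)$ consist of $\infty$, the zeros and poles of the
$g_{i}$, and all other points $t$ such that $g^{v}(t)=g^{w}(t)=1$ for two
linearly independent vectors $v,w \in \Z^{s}$. Every special point lies in
$\Sigma$.

\begin{lemma} \label{lemma:bmz}
The set $\Sigma$ is finite.
\end{lemma}
\begin{proof}
By \cite[Theorem 2]{BMZ}, an irreducible curve in $\Gm^{s}$ over $\Qbar$ which
lies in no translate of a proper subtorus meets the union of the algebraic
subgroups of codimension at least two in a finite set. Since the $g_{i}$ are
independent, this applies to the closure of the image of $(g_{1},\dots,g_{s})$.
As this map has finite fibers, the lemma follows.
\end{proof}

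\subsection{Counting the exceptional primes} \label{s32}

We now show that, for most $q$, the special points account for all points of
small order modulo $q$. The implied constants in this section depend only on the
$g_{i}$.

\begin{proposition} \label{prop:count}
For every $Y \geq 2$ there is a set $\cE(Y)$ of
$O\bigl(Y^{2+2/s}(\log Y)^{2}\bigr)$ primes with the following property. Let
$q \notin \cE(Y)$, let $1 \leq k \leq Y$, and let $\tau \in \PP(\Qbar)$. If each
$g_{i}(\tau)$ reduces modulo $q$ to $0$, $\infty$, or a $k$-th root of unity,
then $\tau$ has the same reduction as some special point.
\end{proposition}
\begin{proof}
Set $\Sigma_{0} = \Sigma - \{\infty\}$ and write
$$g_{i} = c_{i}\prod_{t \in \Sigma_{0}} (T-t)^{e_{i,t}}.$$
Let $L$ be a number field containing $\Sigma_{0}$ and the $c_{i}$. We first put
into $\cE(Y)$ the finitely many $q$ at which some $t \in \Sigma_{0}$ is not
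integral, or at which some $c_{i}$ or some difference of distinct elements of
$\Sigma_{0}$ is not a unit. For the remaining $q$, evaluation of the $g_{i}$
commutes with reduction. We will use repeatedly that an element
$R \in L^{\times}$ reduces to zero modulo at most $[L:\Q]\,h(R)/\log 2$ primes.

Let $q$, $k$, $\tau$ satisfy the hypothesis on the $g_{i}(\tau)$ but not the
conclusion. Suppose first that $\tau$ has the same reduction as some
$t \in \Sigma$. Then $t$ is not special, so some $u=g_{i}(t)$ lies in
$L^{\times}$ and is not a root of unity. It is a unit at $q$, and thus $u^{k}-1$
reduces to zero. This number is non-zero of height $O(k)$. As there are finitely
many $u$, this case accounts for $O(Y^{2})$ primes.

Suppose now that the reduction of $\tau$ differs from that of every point of
$\Sigma$. Then $\tau$ is integral at $q$, and the $\tau-t$ for $t \in \Sigma_{0}$
are units at $q$, as are the $g_{i}(\tau)$. The vectors $v$ such that
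$g^{v}(\tau)$ reduces to $1$ form a subgroup of $\Z^{s}$ of index at most $k$. By
Minkowski's second theorem, the product of its successive minima for the norm
$|\cdot|$ is at most $k$. It therefore contains linearly independent vectors
$v,w$ with $|v| \leq |w|$ and $|v||w|^{s-1} \leq Y$. In particular,
\begin{equation} \label{eq:short}
|v||w| \leq Y^{2/s}.
\end{equation}

We attach to the pair $v,w$ a number $R_{v,w} \in L^{\times}$ which depends on
none of $q$, $k$, $\tau$. Write $g^{v} = A_{v}/B_{v}$ with
$A_{v},B_{v} \in L[T]$ coprime and $B_{v}$ monic, and put $P_{v} = A_{v}-B_{v}$.
This is a non-zero polynomial of degree and height $O(|v|)$, with coefficients
integral at $q$. Let $P_{v}^{*}$ be obtained from $P_{v}$ by dividing out the full
power of $T-t$ for each $t \in \Sigma_{0}$. Since we have divided by a monic
polynomial which is integral at $q$, the polynomial $P_{v}^{*}$ is integral at
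$q$. By the lemmas of Gauss and Gelfond \cite[Lemmas 1.6.3 and 1.6.11]{BG} it
still has height $O(|v|)$. A common root of $P_{v}^{*}$ and $P_{w}$ would be a
point outside $\Sigma$ at which $g^{v}=g^{w}=1$, so these polynomials are
coprime.

If one of $P_{v}^{*}$ and $P_{w}$ is constant, let $R_{v,w}$ be that constant;
otherwise let $R_{v,w}$ be their resultant. In either case $R_{v,w} \neq 0$, and
expanding the Sylvester determinant shows that
$$h(R_{v,w}) \ll |v||w| + |w|\log(2|w|) \ll |v||w|\log Y.$$
Moreover, $R_{v,w} = UP_{v}^{*}+VP_{w}$ for polynomials $U,V$ which are integral
at $q$. Both $P_{v}^{*}(\tau)$ and $P_{w}(\tau)$ reduce to zero, and hence so does
$R_{v,w}$.

There are $O\bigl((ab)^{s-1}\bigr)$ pairs $v,w$ with $|v|=a$ and $|w|=b$. By
(\ref{eq:short}), the number of primes arising in the second case is thus
$$\ll \log Y \sum_{ab \leq Y^{2/s}} (ab)^{s} \ll Y^{2+2/s}(\log Y)^{2},$$
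as required.
\end{proof}

\begin{remark} \label{rmk:theta}
Set
$$\theta_{s} = \frac{s+2}{2s+2}.$$
If $\theta_{s} < \alpha < 1$, then $(1-\alpha)(2+2/s) < 1$. Thus
$\cE(X^{1-\alpha})$ has $O(X^{1-\epsilon})$ elements for some $\epsilon>0$. The
numbers $\theta_{s}$ decrease to $\frac12$, and
$$\theta_{2} = \tfrac23 < 0.668, \qquad \theta_{4} = \tfrac35 < 0.61, \qquad
\theta_{16} = \tfrac{9}{17} < \tfrac{17}{32}.$$
\end{remark}

\section{Local points at the cusps} \label{s4}

\subsection{Frey curves} \label{s41}

Let $K$ be a totally real Galois number field and let $S$ be a finite set of
rational primes containing $2$. A {\it Frey triple of exponent $p$} consists of
non-zero integers $A,B,C$ of $K$ with $A+B+C=0$, such that each prime $\fl$ of
$K$ not above $S$ divides at most one of them and satisfies
$p \mid v_{\fl}(ABC)$. We attach to it the elliptic curve
$$E : y^{2} = x(x-A)(x+B),$$
for which $\Delta = 16(ABC)^{2}$ and $c_{4} = 16(A^{2}+AB+B^{2})$. At a prime
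$\fl$ not above $S$ this model is minimal. It has multiplicative reduction if
$\fl \mid ABC$ and good reduction otherwise.

We use three results, in the form in which they are collected in
\cite[Theorems 5--7]{FS}.
\begin{enumerate}
\item[(a)] There is a finite set $J \subseteq K$ such that every elliptic curve
over $K$ with $j$-invariant outside $J$ is modular. (This is due to Freitas, Le
Hung, and Siksek \cite{FLS}.)
\item[(b)] If $p$ exceeds a constant depending only on $K$, then the mod $p$
representation of any elliptic curve over $K$ which is semistable at the primes
above $p$ is irreducible.
\item[(c)] Let $p \geq 5$ be unramified in $K$. Let $E$ be a modular elliptic
curve over $K$ whose mod $p$ representation is irreducible. Assume that at each
prime above $p$ the curve $E$ is semistable and the valuation of its minimal
discriminant is divisible by $p$. Then this representation arises from a Hilbert
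newform of parallel weight two. Its level is obtained from the conductor of $E$ by
removing the multiplicative primes at which the valuation of the minimal
discriminant is divisible by $p$. (This is level lowering, due to Ribet,
Fujiwara, Jarvis, and Rajaei.)
\end{enumerate}

The elimination of irrational newforms in the next lemma is a standard argument of
Mazur; compare \cite[Section 4.3]{Serre87}.

\begin{lemma} \label{lemma:finite}
There are a constant $p_{0}$ and a finite set $\cF$ of Hilbert newforms over $K$
of parallel weight two, with levels supported above $S$ and with
$a_{\fl}(f) \in \Z$ for all $\fl$ not above $S$, having the following property.
For every Frey triple of exponent $p>p_{0}$ with $j(E) \notin J$ there is
$f \in \cF$ such that
$$a_{\fl}(f) \equiv \pm(\Nm\fl+1) \pmod{p}$$
for all primes $\fl \mid ABC$ not above $S \cup \{p\}$.
\end{lemma}
\begin{proof}
For large $p$ we may apply (a), (b), and (c) to $E$. The level of the resulting
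newform $f$ is supported above $S$. Since the exponent of the conductor of an
elliptic curve at a given prime of $K$ is bounded, $f$ lies in a finite set which
depends only on $K$ and $S$. Let $\fl$ be a prime not above $S \cup \{p\}$.
Comparing traces of Frobenius, we find that modulo a prime above $p$ the
eigenvalue $a_{\fl}(f)$ is congruent to $a_{\fl}(E)$ if $\fl \nmid ABC$, and to
$\pm(\Nm\fl+1)$ if $\fl \mid ABC$.

Suppose that $f$ has an irrational eigenvalue $a_{\fl}(f)$ with $\fl$ not above
$S$, and fix one such $\fl$. Then either $\fl \mid p$, or $p$ divides the norm of
one of the finitely many non-zero algebraic integers $a_{\fl}(f)-m$ with
$m \in \Z$ and $|m| \leq \Nm\fl+1$. Such an $f$ therefore occurs for only finitely
many $p$, and the lemma follows.
\end{proof}

\subsection{Primes of multiplicative reduction} \label{s42}

\begin{lemma} \label{lemma:thin}
Let $f \in \cF$. The set of primes $q \notin S$ lying below a prime $\fq$ of $K$ of
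degree one with $a_{\fq}(f) = \pm 2$ is thin.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the image of a semisimple two dimensional $\ell$-adic Galois
representation attached to $f$. It is a compact $\ell$-adic Lie group on which the
determinant has infinite order. By \cite[Th\'eor\`emes 8 and 10]{Serre81}, the
number of primes of norm at most $X$ whose Frobenius lies in a given closed,
conjugation invariant analytic subset of $\Gamma$ of smaller dimension is
$O(X/(\log X)^{1+\delta})$ for some $\delta>0$. It thus suffices to show that the
trace is not a non-zero constant on any non-empty open subset of $\Gamma$.

If it were, then the same would hold on a coset $gG^{0}$ of the identity component
of the Zariski closure $G$ of $\Gamma$. The group $G^{0}$ is reductive and
non-trivial, so it either contains $\SL_{2}$ or is a torus. The trace is not
constant on a coset of $\SL_{2}$. If $G^{0}$ is the group of scalars, then
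$\tr(gz) = z\tr(g)$ is not a non-zero constant. Otherwise $G^{0}$ acts on two lines
by distinct characters $\chi_{1},\chi_{2}$. If $g$ interchanges these lines, the
trace vanishes on $gG^{0}$. If $g$ preserves them, the trace is
$a\chi_{1}+b\chi_{2}$ with $ab \neq 0$, which is non-constant by the linear
independence of characters.
\end{proof}

\begin{proposition} \label{prop:cusp}
There is a thin set of primes $\cB$, depending only on $K$ and $S$, with the
following property. Let $A,B,C$ be a Frey triple of exponent $p>p_{0}$. Let $q$ be
a prime which splits completely in $K$ and satisfies
$$q \equiv 1 \pmod{p}, \qquad 2\sqrt{q}+2 < p.$$
If a prime $\fq$ of $K$ above $q$ divides $ABC$, then $q \in \cB$.
\end{proposition}
\begin{proof}
Let $\cB$ be the union of $S$, the set of primes above which some element of $J$ is
not integral, and the sets of Lemma~\ref{lemma:thin} for $f \in \cF$. We may assume
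that $q \notin S$. Then $E$ has multiplicative reduction at $\fq$, so that
$q \in \cB$ if $j(E) \in J$. Otherwise Lemma~\ref{lemma:finite} provides
$f \in \cF$ with
$$a_{\fq}(f) \equiv \pm(q+1) \equiv \pm 2 \pmod{p}.$$
By \cite{Blasius} we have $|a_{\fq}(f)| \leq 2\sqrt{q}$. Since $2\sqrt{q}+2<p$, it
follows that $a_{\fq}(f) = \pm 2$, as desired.
\end{proof}

\section{Insoluble Fermat equations} \label{s5}

\subsection{Cyclotomic factorization} \label{s51}

Let $r \geq 5$ be a prime and let $d$ be a positive integer. Let $\zeta$ be a
primitive $r$-th root of unity, let $H$ be the class number of $\Q(\zeta)$, and let
$\fr = (1-\zeta)$. For $j \in (\Z/r\Z)^{\times}$ let $\sigma_{j}$ be the
automorphism of $\Q(\zeta)$ sending $\zeta$ to $\zeta^{j}$. Write
$$\Phi(x,y) = \frac{x^{r}+y^{r}}{x+y} = \prod_{j \neq 0} (x+\zeta^{j}y);$$
this form is positive definite.

We call an integral ideal $\fd$ of $\Q(\zeta)$ {\it admissible} if it divides
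$d\fr$, is not divisible by $\fr^{2}$, and has the property that no prime other than
$\fr$ divides $\sigma_{j}\fd$ for two different values of $j$. There are finitely
many admissible ideals. For each of them, fix a generator $\gamma$ of $\fd^{H}$ and
set
$$d_{1} = \Nm\fd, \qquad d_{0} = d/d_{1} \in \Q^{\times}.$$
We attach to $\fd$ the rational functions
$$g_{0} = \frac{d_{1}}{d_{0}^{r-1}} \cdot \frac{(T+1)^{r-1}}{\Phi(T,1)}, \qquad
g_{j} = \frac{\sigma_{-j}\gamma}{\sigma_{j}\gamma}
\left( \frac{T+\zeta^{j}}{T+\zeta^{-j}} \right)^{H} \quad (j \neq 0).$$
The group $\Gal(\Qbar/\Q)$ fixes $g_{0}$ and permutes the other $g_{j}$, and
$g_{-j}=g_{j}^{-1}$. By considering orders of vanishing, first at $-1$ and then at
the $-\zeta^{j}$, one sees that the
$$s = \frac{r+1}{2}$$
functions $g_{0},g_{1},\dots,g_{(r-1)/2}$ are independent.

\begin{lemma} \label{lemma:descent}
Let $x,y,z$ be a primitive solution of (\ref{eq:main}) with $p \nmid 2r$. Then there
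is an admissible ideal for which each $g_{j}(x/y)$ is the $p$-th power of an element
of $\Q(\zeta)^{\times}$.
\end{lemma}
\begin{proof}
As $\gcd(x,y)=1$, a prime $\fl \neq \fr$ divides at most one of the $r$ numbers
$x+\zeta^{j}y$. If it divides $x+\zeta y$, then
$v_{\fl}(x+\zeta y) = v_{\fl}(d)+pv_{\fl}(z)$. If $\fr$ divides $x+\zeta y$, then $r$
divides $x+y$ but not $y$, so that $v_{\fr}(x+\zeta y)=1$. Let $\fd$ be the product of
$\fr^{v_{\fr}(x+\zeta y)}$ and of the $\fl^{v_{\fl}(d)}$ for the primes
$\fl \neq \fr$ dividing $x+\zeta y$. Then $\fd$ is admissible and
$$(x+\zeta y) = \fd\fa^{p}$$
for an integral ideal $\fa$.

Taking norms gives $\Phi(x,y) = d_{1}(\Nm\fa)^{p}$, and hence
$x+y = d_{0}(z/\Nm\fa)^{p}$. Thus $g_{0}(x/y)$ is a $p$-th power. We also have
$(x+\zeta y)^{H} = \varepsilon\gamma\xi^{p}$ with $\varepsilon$ a unit and $\xi$ a
generator of $\fa^{H}$, so that
$$g_{1}(x/y) = (\varepsilon/\bar{\varepsilon}) \cdot (\xi/\bar{\xi})^{p}.$$
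The first factor is a root of unity in $\Q(\zeta)$, which is a $p$-th power since
$p \nmid 2r$. The remaining $g_{j}(x/y)$ are conjugates of $g_{1}(x/y)$.
\end{proof}

\subsection{Determination of the special points} \label{s52}

The hypothesis on $d$ in Theorem~\ref{mt1} enters only through the following
proposition.

\begin{proposition} \label{prop:special}
Let $\fd$ be admissible. If the functions $g_{j}$ have a special point $t \neq -1$,
then $d$ is a sum of the $r$-th powers of two coprime integers.
\end{proposition}
\begin{proof}
Since $r \geq 5$, there is $j \neq 0$ with $t \neq -\zeta^{\pm j}$. Then $g_{j}(t)$ is
a root of unity. As $|\sigma_{-j}\gamma| = |\sigma_{j}\gamma|$, either $t=\infty$ or
$t$ is equidistant from $-\zeta^{j}$ and $-\zeta^{-j}$; that is, $t$ is a real point
of $\PP$. It is therefore not a zero or pole of any of our functions, and all of them
take roots of unity as values at $t$.

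Write $t = x_{0}/y_{0}$, where $x_{0},y_{0}$ are real algebraic numbers with
$x_{0}+y_{0}=d_{0}$. The root of unity $g_{0}(t) = d_{1}/\Phi(x_{0},y_{0})$ is
positive, so that
\begin{equation} \label{eq:zero}
\Phi(x_{0},y_{0}) = d_{1}, \qquad x_{0}^{r}+y_{0}^{r} = d.
\end{equation}
Each Galois conjugate of $t$ is also a special point different from $-1$. Thus each
conjugate of $x_{0}$ is a real solution of $x^{r}+(d_{0}-x)^{r}=d$. Because $r$ is odd
and $d_{0}>0$, the left-hand side is a strictly convex function of $x$. It is symmetric
about $d_{0}/2$, so the only real solutions are $x_{0}$ and $y_{0}$. Hence $x_{0}$ and
$y_{0}$ are either rational numbers or conjugate quadratic irrationals.

We claim that $x_{0}$ and $y_{0}$ are coprime algebraic integers. Let $v$ be a
non-archimedean valuation of $\Qbar$ and put $m = \min(v(x_{0}),v(y_{0}))$; we must
show that $m=0$. For $j \neq 0$ set
$$b_{j} = v(x_{0}+\zeta^{j}y_{0}), \qquad e_{j} = v(\sigma_{j}\fd).$$
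Since $g_{j}(t)$ is a unit, and by (\ref{eq:zero}), we have
\begin{equation} \label{eq:vals}
b_{j}-b_{-j} = e_{j}-e_{-j}, \qquad \sum_{j \neq 0} b_{j} = \sum_{j \neq 0} e_{j}.
\end{equation}
Assume first that $v$ does not lie above $r$. Then $\min(b_{j},b_{-j})=m$, while
$\min(e_{j},e_{-j})=0$ by admissibility. The first equation of (\ref{eq:vals}) gives
$b_{j}=e_{j}+m$, and the second then gives
\begin{equation} \label{eq:be}
m=0, \qquad b_{j}=e_{j}.
\end{equation}
If $v$ lies above $r$, normalize it so that $v(1-\zeta)=1$. The $e_{j}$ now have a
common value $e \in \{0,1\}$, so that $b_{j}=b_{-j}$. As $v(\zeta^{j}-\zeta^{-j})=1$,
we have $m \leq \min(b_{j},b_{-j}) \leq m+1$. The second equation of (\ref{eq:vals})
now shows that $m \leq e \leq m+1$, whence $|m| \leq 1$. On the other hand, $x_{0}$ and
$y_{0}$ lie in a field of degree at most two, so that $m$ is an integer multiple of
$v(r)/2 = (r-1)/2 \geq 2$. Thus $m=0$, which proves the claim.

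If $x_{0}$ and $y_{0}$ are rational, then the proposition follows from
(\ref{eq:zero}). Suppose instead that they are conjugate quadratic irrationals. Then
$y_{0}/x_{0}$ is special as well. Applying (\ref{eq:be}) to both points, we find for
$v$ not above $r$ that
$$e_{j} = v(y_{0}+\zeta^{j}x_{0}) = v(x_{0}+\zeta^{-j}y_{0}) = e_{-j},$$
so that $e_{j}=0$. Therefore $\fd$ divides $\fr$, and
$\Phi(x_{0},y_{0}) = d_{1} \leq r$.

We show that this is impossible. Note that $x_{0}y_{0}$ is a non-zero integer, that
$d_{0}$ is a positive integer, and that $|x_{0}| \neq |y_{0}|$. If $x_{0}y_{0}<0$, then
the inequality of arithmetic and geometric means gives
$$\Phi(x_{0},y_{0}) = \sum_{i=0}^{r-1} |x_{0}|^{i}|y_{0}|^{r-1-i}
> r|x_{0}y_{0}|^{(r-1)/2} \geq r.$$
If $x_{0}y_{0}>0$, then $d_{0}^{2} > 4x_{0}y_{0} \geq 4$, so that $d_{0} \geq 3$. By
convexity,
$$\Phi(x_{0},y_{0}) = \frac{x_{0}^{r}+y_{0}^{r}}{d_{0}} \geq
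\left(\frac{d_{0}}{2}\right)^{r-1} \geq \left(\frac32\right)^{r-1} > r.$$
In both cases we have a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{mt1}} \label{s53}

Assume that $d$ is not a sum of the $r$-th powers of two coprime integers. We verify
the hypothesis of Proposition~\ref{prop:criterion} for $\cP = \cP_{r,d}$, $N=r$, and
$\theta = \theta_{s}$, where $s=(r+1)/2$. Fix $\alpha$ with $\theta_{s}<\alpha<1$, let
$X$ be large, and put $Y = X^{1-\alpha}$. Let $\cE$ be the union over all admissible
ideals of the sets $\cE(Y)$ of Proposition~\ref{prop:count}. By
Remark~\ref{rmk:theta}, it has $O(X^{1-\epsilon})$ elements for some $\epsilon>0$. Let
$\cB$ be the thin set of Proposition~\ref{prop:cusp} for $K = \Q(\zeta+\zeta^{-1})$ and
the set $S$ of primes dividing $2rd$.

Let $p \in \cP_{r,d}$ with $p>X^{\alpha}$, and let $q \leq X$ be a prime with
$q \equiv 1 \pmod{rp}$. We claim that $q \in \cE \cup \cB$. Choose a primitive solution
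$x,y,z$ of (\ref{eq:main}) and an admissible ideal as in Lemma~\ref{lemma:descent}.
Since $q$ splits completely in $\Q(\zeta)$, each $g_{j}(x/y)$ reduces to $0$, $\infty$,
or a $p$-th power in $\F_{q}^{\times}$. The latter is a $k$-th root of unity, with
$k = (q-1)/p \leq Y$. If $q \notin \cE$, then $x/y$ has the same reduction as a special
point. By Proposition~\ref{prop:special} this point is $-1$, so that $q \mid x+y$.

We now use the Frey curve of \cite{Freitas}. For $i=0,1,2$ set
$\omega_{i} = \zeta^{i}+\zeta^{-i}$ and
$$f_{i} = (x+\zeta^{i}y)(x+\zeta^{-i}y) = x^{2}+\omega_{i}xy+y^{2},$$
and put
$$A = (\omega_{1}-\omega_{2})f_{0}, \qquad B = (\omega_{2}-\omega_{0})f_{1}, \qquad
C = (\omega_{0}-\omega_{1})f_{2}.$$
These are non-zero integers of $K$ with sum zero. Away from $S$ the differences of the
$\omega_{i}$ are units, the $x+\zeta^{j}y$ are pairwise coprime with valuations
divisible by $p$, and $\Q(\zeta)/K$ is unramified. Thus $A,B,C$ is a Frey triple of
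exponent $p$, and $q$ divides $A$. As $\alpha>\frac12$ and $X$ is large, we have
$p>p_{0}$ and $2\sqrt{q}+2<p$. Proposition~\ref{prop:cusp} shows that $q \in \cB$, as
claimed.

For a given $q \leq X$ there is at most one prime $p>X^{\alpha}$ dividing $q-1$. The
left-hand side of (\ref{eq:hyp}) is therefore at most the number of elements of
$\cE \cup \cB$ up to $X$, and (\ref{eq:hyp}) follows. Finally, $s \geq 16$ when
$r \geq 31$, and $s \geq 4$ when $r \geq 7$. In view of Remark~\ref{rmk:theta}, the two
assertions of Theorem~\ref{mt1} follow from the two parts of
Proposition~\ref{prop:criterion}. \qed

\begin{remark}
The value $\frac{17}{32}$ affects only the bound $r \geq 31$. Since
$\theta_{s} = \frac12 + \frac{1}{r+3}$, a version of Proposition~\ref{prop:mikawa} with
any exponent greater than $\frac12$, such as the earlier one of Baker and Harman
\cite{BH}, yields (\ref{eq:sum}) for all sufficiently large $r$.
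\end{remark}

\subsection{Proof of Theorem~\ref{mt2}} \label{s54}

Let $L_{1},\dots,L_{n}$ and $\cP$ be as in the theorem. Any three of the forms satisfy
a linear relation with non-zero integer coefficients; fix one such relation for each
triple. Put $s=n-1$ and
$$g_{i} = L_{i}(T,1)/L_{n}(T,1) \qquad (1 \leq i \leq s).$$
These functions have distinct zeros and a common pole, so they are independent.

Suppose that $t$ is a special point which is not a zero of any $L_{i}$. Then all of the
ratios $L_{i}/L_{j}$ take roots of unity as values at $t$. Let
$aL_{1}+bL_{2}+cL_{3}=0$ be the chosen relation, and let $\xi$ and $\eta$ be the values
of $L_{2}/L_{1}$ and $L_{3}/L_{1}$, so that $a+b\xi+c\eta=0$. If $\xi=\pm1$, then $t$ is
rational and all of the ratios are $\pm 1$. After scaling we obtain a point of $\Q^{2}$
at which each $L_{i}$ is $\pm1$, contrary to hypothesis. Thus $\xi$ is not real, and
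neither is $\eta$. The equation $|a+b\xi|^{2}=c^{2}$ shows that $\xi+\bar{\xi}$ is
rational, so that $\Q(\xi)$ is an imaginary quadratic field containing $\eta$. As
$a \neq 0$, we have $\eta \neq \pm\xi$. It follows that, up to sign, $\xi$ and $\eta$
are the two primitive cube roots of unity, and hence that $|a|=|b|=|c|$. In this case
$\cP$ contains no odd prime by Fermat's last theorem \cite{Wiles,TW}, and there is
nothing more to prove. We may therefore assume that every special point is a zero of
some $L_{i}$.

Fix $\alpha$ with $\theta_{s}<\alpha<1$ and let $X$ be large. Let $p \in \cP$ with
$p>X^{\alpha}$, say $L_{i}(x,y) = z_{i}^{p}$ with $z_{i} \in \Q^{\times}$, and let
$q \leq X$ be a prime with $q \equiv 1 \pmod{p}$. The $g_{i}(x/y)$ are $p$-th powers.
Thus if $q \notin \cE(X^{1-\alpha})$, Proposition~\ref{prop:count} shows that $x/y$ has
the same reduction as the zero of one of the forms, which we may renumber as $L_{1}$.
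Since $q>X^{\alpha}$ is large, $(L_{1}/L_{2})(x,y)$ then reduces to zero. Multiply
$z_{1},z_{2},z_{3}$ by a common rational factor so that they become integers with
greatest common divisor one; then $q \mid z_{1}$. If $aL_{1}+bL_{2}+cL_{3}=0$ is the
chosen relation, then
$$az_{1}^{p}, \quad bz_{2}^{p}, \quad cz_{3}^{p}$$
is a Frey triple of exponent $p$ over $\Q$, where $S$ consists of $2$ and the primes
dividing a coefficient of one of the chosen relations. By Proposition~\ref{prop:cusp},
$q$ lies in a fixed thin set.

As in Section~\ref{s53}, this proves (\ref{eq:hyp}) with $N=1$ and $\theta=\theta_{s}$.
We always have $\theta_{s} \leq \frac23$, and $\theta_{s} \leq \frac{9}{17}$ when
$n \geq 17$. Theorem~\ref{mt2} now follows from Proposition~\ref{prop:criterion}. \qed

\begin{thebibliography}{99}

\bibitem{AHB}
L.~M. Adleman and D.~R. Heath-Brown, \emph{The first case of Fermat's last theorem},
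Invent. Math. \textbf{79} (1985), 409--416.

\bibitem{BH}
R.~C. Baker and G.~Harman, \emph{The Brun--Titchmarsh theorem on average}, Analytic
number theory, Vol.~1, Progr. Math. \textbf{138}, Birkh\"auser, 1996, 39--103.

\bibitem{BCMOS}
F.~Barroero, L.~Capuano, L.~M\'erai, A.~Ostafe, and M.~Sha, \emph{Multiplicative and
linear dependence in finite fields and on elliptic curves modulo primes}, Int. Math.
Res. Not. (2022).

\bibitem{BCDF}
N.~Billerey, I.~Chen, L.~Dieulefait, and N.~Freitas, \emph{A multi-Frey approach to
Fermat equations of signature $(r,r,p)$}, Trans. Amer. Math. Soc. \textbf{371} (2019),
8651--8677.

\bibitem{Blasius}
D.~Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, Noncommutative
geometry and number theory, Aspects Math. \textbf{E37}, Vieweg, 2006, 35--56.

\bibitem{BG}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University
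Press, 2006.

\bibitem{BMZ}
E.~Bombieri, D.~Masser, and U.~Zannier, \emph{Intersecting a curve with algebraic
subgroups of multiplicative groups}, Int. Math. Res. Not. (1999), no.~20, 1119--1140.

\bibitem{CKSZ}
M.-C. Chang, B.~Kerr, I.~E. Shparlinski, and U.~Zannier, \emph{Elements of large order
on varieties over prime finite fields}, J. Th\'eor. Nombres Bordeaux \textbf{26} (2014),
579--593.

\bibitem{Darmon}
H.~Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last theorem},
Duke Math. J. \textbf{102} (2000), 413--449.

\bibitem{Fouvry}
\'E.~Fouvry, \emph{Th\'eor\`eme de Brun--Titchmarsh; application au th\'eor\`eme de
Fermat}, Invent. Math. \textbf{79} (1985), 383--407.

\bibitem{Freitas}
N.~Freitas, \emph{Recipes to Fermat-type equations of the form $x^r+y^r=Cz^p$}, Math. Z.
\textbf{279} (2015), 605--639.

\bibitem{FLS}
N.~Freitas, B.~V. Le~Hung, and S.~Siksek, \emph{Elliptic curves over real quadratic
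fields are modular}, Invent. Math. \textbf{201} (2015), 159--206.

\bibitem{FN}
N.~Freitas and F.~Najman, \emph{Two results on $x^r+y^r=dz^p$}, Proc. Amer. Math. Soc.
\textbf{152} (2024).

\bibitem{FS}
N.~Freitas and S.~Siksek, \emph{The asymptotic Fermat's last theorem for five-sixths of
real quadratic fields}, Compos. Math. \textbf{151} (2015), 1395--1415.

\bibitem{Goldfeld}
M.~Goldfeld, \emph{On the number of primes $p$ for which $p+a$ has a large prime
factor}, Mathematika \textbf{16} (1969), 23--27.

\bibitem{HK}
E.~Halberstadt and A.~Kraus, \emph{Courbes de Fermat: r\'esultats et probl\`emes},
J. Reine Angew. Math. \textbf{548} (2002), 167--234.

\bibitem{HR}
H.~Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

\bibitem{Harman}
G.~Harman, \emph{Prime-detecting sieves}, Princeton University Press, 2007.

\bibitem{Kraus}
A.~Kraus, \emph{Sur l'\'equation $a^3+b^3=c^p$}, Experiment. Math. \textbf{7} (1998),
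1--13.

\bibitem{Mikawa}
H.~Mikawa, \emph{On primes in arithmetic progressions}, Tsukuba J. Math. \textbf{25}
(2001), 121--153.

\bibitem{MV}
H.~L. Montgomery and R.~C. Vaughan, \emph{The large sieve}, Mathematika \textbf{20}
(1973), 119--134.

\bibitem{Motohashi}
Y.~Motohashi, \emph{A note on the least prime in an arithmetic progression with a prime
difference}, Acta Arith. \textbf{17} (1970), 283--285.

\bibitem{Serre81}
J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev},
Publ. Math. IH\'ES \textbf{54} (1981), 123--201.

\bibitem{Serre87}
J.-P. Serre, \emph{Sur les repr\'esentations modulaires de degr\'e $2$ de
$\Gal(\Qbar/\Q)$}, Duke Math. J. \textbf{54} (1987), 179--230.

\bibitem{TW}
R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann.
of Math. \textbf{141} (1995), 553--572.

\bibitem{Wiles}
A.~Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math.
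\textbf{141} (1995), 443--551.

\end{thebibliography}

\end{document}
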